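\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{\textbf{On saddle measures with a minimal Lyapunov exponent on $\C\PP^2$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an endomorphism of $\C\PP^2$ of degree $d\geq2$, with Green current $T$. Let $\nu$ be an ergodic measure of entropy $\log d$ with Lyapunov exponents $\lambda_1>0>\lambda_2>-\infty$. Its conditional measures on unstable manifolds are slices of $T$, and they are absolutely continuous exactly when $\lambda_1=\frac12\log d$. We prove that this happens in two cases only: $\nu$ lives on an algebraic curve on which the dynamics is of Latt\`es type, or an iterate of $f$ preserves a pencil of lines and acts on it by a Latt\`es map. No uniform hyperbolicity is assumed.
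\end{abstract}

\section{Introduction}

Consider a holomorphic endomorphism $f$ of $\PP^2$ of degree $d\geq2$. Its Green current $T=\lim d^{-n}(f^n)^*\omega_{\PP^2}$ has continuous local potentials and satisfies $f^*T=dT$. It can therefore be sliced by any holomorphic curve, and its square $\mu=T\wedge T$ is the equilibrium measure.

These objects are expected to be singular unless $f$ has an algebraic origin. On $\PP^1$, Zdunik \cite{Z} proved that only Latt\`es maps have an absolutely continuous measure of maximal entropy. On $\PP^2$, Berteloot--Loeb \cite{BL} and Berteloot--Dupont \cite{BD} characterized Latt\`es maps by the regularity of $T$ and of $\mu$. This is the case where both exponents of $\mu$ reach the Briend--Duval bound $\frac12\log d$ \cite{BrD}.

The case of a single minimal exponent is more delicate. Dujardin \cite{Duj} showed that it occurs when $\mu\ll T\wedge\omega_{\PP^2}$. Dupont and Tapiero \cite{DT} compared $\mu$ with the slices of $T$ in that situation. They suggested that a minimal exponent should go together with regularity of $T$, and perhaps with a one-dimensional Latt\`es factor. Tapiero \cite{Ta} obtained invariant foliations under additional regularity assumptions.

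All these results concern the repelling measure $\mu$. \textbf{We solve the corresponding problem for the saddle measures attached to $T$.} By a \emph{saddle measure} we mean an ergodic invariant probability measure with exponents $\lambda_1>0>\lambda_2>-\infty$. Its entropy is at most $\log d$ \cite{dT2}. Those of entropy $\log d$ arise in the study of the Julia set outside the support of $\mu$, and of attracting sets \cite{dT1,Di,Da}. Their conditional measures on unstable manifolds are slices of $T$, and Ruelle's inequality gives $\lambda_1\geq\frac12\log d$.

We call \emph{Latt\`es curve} a periodic irreducible algebraic curve whose return map lifts, on the normalization, to a Latt\`es map of $\PP^1$ or to an endomorphism of an elliptic curve. An \emph{SRB measure} is one whose conditional measures on unstable manifolds are absolutely continuous.

\begin{thm}\label{main}
Let $\nu$ be a saddle measure of entropy $\log d$. The following are equivalent.
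\begin{enumerate}
\item $\lambda_1=\frac12\log d$.
\item $\nu$ is an SRB measure.
\item The slice of $T$ by almost every unstable manifold is absolutely continuous.
\item Either $\nu$ is carried by a cycle of Latt\`es curves, or an iterate of $f$ preserves a pencil of lines and acts on it by a Latt\`es map.
\end{enumerate}
\end{thm}

The equivalence of the first three items is classical; the new statement is that they imply the fourth. Thus the Latt\`es factor does exist as soon as $\nu$ is not carried by an algebraic curve. Both alternatives occur, see Section \ref{sec:ex}. Each of them provides a periodic curve, and a very general endomorphism has none \cite{Fa}.

\begin{cor}
Assume that $f$ has no periodic algebraic curve. Then every saddle measure of entropy $\log d$ satisfies $\lambda_1>\frac12\log d$, and the slices of $T$ by its typical unstable manifolds are singular.
\end{cor}

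The closest earlier result is the theorem of Cantat--Dupont \cite{CD} on automorphisms of projective surfaces. We borrow its starting point: the unstable manifolds are entire curves on which $T$ is the Euclidean area form, and such curves form a compact family. In \cite{CD} both exponents are extremal, and the invariant manifolds are organized in two laminations. Here only one exponent is known, stable manifolds have no uniform size, and unstable manifolds cross each other.

These crossings are our main tool. We work along the unstable manifold of one saddle point. A Liouville argument shows that the nearby unstable manifolds are not confined to a real hypersurface (Section \ref{sec:real}). Interpolating the Green function between them, in the spirit of Journ\'e \cite{Jo}, we find that the stable direction is holomorphic along the curve, and that its two values agree at self-crossings (Section \ref{sec:jet}). There are many crossings (Section \ref{sec:cross}), so an auxiliary polynomial shows that this direction is algebraic (Section \ref{sec:alg}). This last step is a transcendental version of the degree reduction of Guth--Katz \cite{GK}.

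Our proof needs a finite negative exponent. It does not treat $\mu$ itself, and it leaves the following question open.

\begin{question}
Assume that $T$ has a non-zero absolutely continuous part. Does $f$ have a Latt\`es curve, or an iterate preserving a pencil of lines with a Latt\`es action?
\end{question}

\section{Classical results}

\subsection{Green function and flat curves}

Let $F$ be a homogeneous lift of $f$ to $\C^3$ and $G=\lim d^{-n}\log\|F^n\|$. This plurisubharmonic function is a potential of $T$. It satisfies $G\circ F=dG$ and $G(cz)=G(z)+\log|c|$, and $G-\log\|\cdot\|$ is continuous and bounded on $\C^3\setminus\{0\}$. An entire curve on which $T$ vanishes has a lift on which $G=0$. This lift is bounded, so the curve is constant.

\begin{defn}
A \emph{flat curve} is a holomorphic map $\chi:\C\to\C^3\setminus\{0\}$ such that $G(\chi(t))=|t|^2$. We use the same letter for its projection to $\PP^2$.
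\end{defn}

An entire curve of $\PP^2$ has a flat lift if and only if its slice is $dd^c|t|^2$. Since $\|\chi(t)\|\asymp e^{|t|^2}$, the set of flat curves is compact. It is preserved by rotations of $t$, by scalars of modulus one, by $\chi\mapsto F(\chi(t/\sqrt d))$, and by the translations
$$\tau_b\chi(t)=e^{-2\bar bt-|b|^2}\chi(t+b).$$

\subsection{Unstable manifolds}\label{sec:unst}

Let $\nu$ be a saddle measure of entropy $\log d$, and $(\hat f,\hat\nu)$ its natural extension. We refer to \cite{QZ,DDG,dTN} for Pesin theory with critical points. Almost every $\hat x$ has an unstable manifold parametrized by an entire curve $\xi_{\hat x}$, with $\|\xi_{\hat x}'(0)\|=1$ and
$$f\circ\xi_{\hat x}(t)=\xi_{\hat f\hat x}(a(\hat x)t),\qquad \int\log|a|\,d\hat\nu=\lambda_1 .$$
Two parametrizations of the same manifold differ by an affine map. We put $m_{\hat x}=\xi_{\hat x}^*T$. This measure is non-zero, so by recurrence its support contains $0$ almost surely.

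Items 1 and 2 of Theorem \ref{main} are equivalent by the characterization of Pesin's formula \cite{QZ}. Items 2 and 3 are equivalent because the conditional measures of $\hat\nu$ are the normalized slices of $T$. We recall the argument of \cite{BLS} for this. Let $\mathcal P$ be an increasing generating partition subordinate to the unstable manifolds, and $M(\hat x)\in\,]0,\infty[$ the mass of the slice on $\mathcal P(\hat x)$. The relative mass of $(\hat f^{-n}\mathcal P)(\hat x)$ in $\mathcal P(\hat x)$ is $d^{-n}M(\hat f^n\hat x)/M(\hat x)$. The integral of minus its logarithm is $n\log d=H(\hat f^{-n}\mathcal P\,|\,\mathcal P)$. This is the equality case in Jensen's inequality, for every $n$, and the claim follows.

We use Katok's closing lemma and the graph transform \cite{K,dTN} in the following form.

\begin{thm}\label{katok}
There exist a set $\Delta$ of positive $\hat\nu$-measure, a bidisc, and a periodic saddle point $p$ whose orbit avoids the critical set, with these properties.
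\begin{enumerate}
\item The local stable manifolds of $p$ and of the points of $\Delta$ are vertical graphs, pairwise disjoint or equal. Their local unstable manifolds are horizontal graphs, which cross each vertical one transversally.
\item The local unstable manifolds of $\Delta$ are limits of pieces of $W^u(p)$.
\item The local stable manifolds of $\Delta$ are limits of vertical graphs which are sent into $W^s_{loc}(p)$ by iterates of $f$, locally invertible along them. The orders of these iterates are multiples of the period of $p$.
\end{enumerate}
\end{thm}

\subsection{Two estimates}

We write $\|\cdot\|_r$ for the supremum norm on the disc or polydisc of radius $r$. Let $r'<r$.

\begin{lemme}\label{sampling}
Let $\mathcal E$ be a vector space of bounded holomorphic maps on $\D_r^k$, closed under bounded pointwise limits. Let $(L_i)$ be real linear forms on $\mathcal E$, continuous for $\|\cdot\|_{r'}$, with common kernel $\{0\}$. For every $\varepsilon>0$ there are a finite set $I$ and a constant $C$ such that
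$$\|u\|_{r'}\leq\varepsilon\|u\|_r+C\max_{i\in I}|L_iu|\qquad(u\in\mathcal E).$$
\end{lemme}

\begin{proof}
By Montel's theorem, $\{\|u\|_r\leq1,\ \|u\|_{r'}\geq\varepsilon\}$ is compact for $\|\cdot\|_{r'}$. It is covered by the open sets $\{L_i\neq0\}$.
\end{proof}

The second estimate is the two constants theorem. If $K\subset\overline\D_{r'}$ is compact and non-polar, there is $\theta>0$, depending only on $r,r'$ and a lower bound for the capacity of $K$, such that
\begin{equation}\label{two}
\sup_{\D_{r'}}v^+\leq(1-\theta)\sup_{\D_r}v^+
\end{equation}
for every subharmonic function $v$ on $\D_r$ with $v\leq0$ on $K$.

\section{A saddle point with a flat unstable manifold}

From here to Section \ref{sec:alg}, we assume that $\nu$ satisfies the first three items of Theorem \ref{main} and is not carried by an algebraic curve.

\subsection{Flatness}

\begin{prop}\label{flat}
For almost every $\hat x$, the measure $m_{\hat x}$ is a positive multiple of $dd^c|t|^2$.
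\end{prop}

\begin{proof}
Since $\nu$ is SRB, the origin is almost surely a Lebesgue point of $m_{\hat x}$, with a finite density $c(\hat x)$. Let $a_n$ be the cocycle generated by $a$. The invariance of $T$ gives
$$m_{\hat f^n\hat x}(\D_1)=d^n\,m_{\hat x}(\D_{1/|a_n|}).$$
Suppose that $c=0$ on a set $E$ of positive measure. We may assume that $m_{\hat x}(\D_1)$ is bounded below on $E$. Then $|a_n|^2d^{-n}\to0$ along the return times to $E$. This contradicts Atkinson's recurrence theorem \cite{At}, since $\log(|a|^2/d)$ has mean zero.

So $c>0$, and we rescale the parametrizations to make the density that of $dd^c|t|^2$. Then $|a|^2=d$, and $m_{\hat f^n\hat x}$ is a normalized blow-up of $m_{\hat x}$ at $0$. It tends to $dd^c|t|^2$, and Poincar\'e recurrence concludes.
\end{proof}

\subsection{Local coordinates}

Replacing $f$ by an iterate, we assume that the point $p$ of Theorem \ref{katok} is fixed. Its multipliers satisfy $0<|\beta|<1<|\alpha|$. We linearize $f$ on its two invariant curves, as well as its normal derivative along them. This gives coordinates near $p$ in which
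$$f(x,y)=\big(\alpha x(1+O(xy)),\ \beta y(1+O(xy))\big).$$
We work on a small bidisc $\D_r^2$, the chart being defined on a much larger one. We call $\{y=0\}$ \emph{the axis}, and we fix $r'$ with $r/|\alpha|<r'<r$. For orbit segments $(x_j,y_j)_{0\leq j\leq n}$ in the bidisc, $\sum_j|x_jy_j|$ tends uniformly to $0$ with $1/n$. Hence
\begin{equation}\label{lin}
x_n=\alpha^nx_0(1+o(1)),\qquad y_n=\beta^ny_0(1+o(1)).
\end{equation}

Let $\phi$ be the entire curve such that $\phi(t)=(t,0)$ near $0$ and $f\circ\phi(t)=\phi(\alpha t)$. It parametrizes $W^u(p)$. By Item 2 of Theorem \ref{katok}, \emph{it is not contained in an algebraic curve}.

By Proposition \ref{flat}, some flat curve $\chi$ crosses $\{x=0\}$ transversally at $t=0$. By \eqref{lin}, $f^n\circ\chi(t/\alpha^n)$ tends to $\phi(ct)$ for some $c\neq0$. The slices of these curves are $(d/|\alpha|^2)^n\,dd^c|t|^2$, and they converge to a non-zero measure. Therefore $|\alpha|^2=d$ and, after rescaling $x$, the curve $\phi$ is flat. We choose its lift so that $F\circ\phi(t)=\phi(\alpha t)$.

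Let $s(x,y)\in\C^3$ be a local holomorphic lift of the identity with $s(x,0)=\phi(x)$. In the coordinates $(x,y,u)\mapsto e^us(x,y)$ we have
$$F(x,y,u)=(f(x,y),\,du+h(x,y)),\qquad G=\re u+g(x,y),$$
with $h(x,0)=0$, $g(x,0)=|x|^2$ and $g\circ f=dg-\re h$. For $j\leq2$, the operator $k\mapsto dk(y)-\alpha^jk(\beta y)$ is invertible on holomorphic functions vanishing at $0$. Multiplying $s$ successively by suitable factors $\exp(x^jk(y))$, we may thus assume that $h=O(x^3y)$.

\begin{lemme}\label{expansion}
We have $g(x,y)=|x|^2(1+o(1))$ as $x\to0$, uniformly in $y$.
\end{lemme}

\begin{proof}
Iterate until $|x_n|\asymp r$. Then $g(x,y)=d^{-n}g(x_n,y_n)+\sum_{j<n}d^{-j-1}\re h(x_j,y_j)$. The first term is $|x|^2(1+o(1))$, by \eqref{lin} and the continuity of $g$. The sum is $O(|x|^2\sum|x_jy_j|)=o(|x|^2)$.
\end{proof}

Let $\chi=(x(t),y(t),u(t))$ be a flat curve with $x(0)=0$. By the lemma, $|t|^2=\re u(t)+|x(t)|^2(1+o(1))$. Averaging on circles gives $|x'(0)|=1$, and then $\re u=o(|t|^2)$. After a rotation and multiplication by a scalar, we get
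\begin{equation}\label{norm}
x(t)=t+O(t^2),\qquad u(t)=O(t^3).
\end{equation}
Let $\mathcal C$ be the set of flat curves satisfying \eqref{norm}. Let $y(\chi)$ be the value of $y$ at $t=0$, and
$$Y=\{y(\chi):\chi\in\mathcal C\}.$$
The operator $\cR\chi(t)=F(\chi(t/\alpha))$ preserves $\mathcal C$ and multiplies $y(\chi)$ by $\beta$. By \eqref{lin}, $\cR^n\chi\to\phi$, and for large $n$ this curve contains a graph over $\D_r$ of the form
\begin{equation}\label{graph}
y=\beta^n\big(y(\chi)+o(1)\big).
\end{equation}

\subsection{Homoclinic points}\label{sec:horse}

Let $B$ be the set of $b\in\D_{r'}$ such that some iterate $f^m$ is locally invertible at $(b,0)$ and sends it to a point $(0,y_b)$ of the bidisc. We denote by $\Sigma_b$ the germ of $f^{-m}(\{x=0\})$ at $(b,0)$. It is transverse to the axis by \eqref{norm}, and $g$ is harmonic on it. For large $n$, its pull-back by $f^n$ in the bidisc is a graph
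\begin{equation}\label{vert}
\Sigma_{b,n}:\quad x=\alpha^{-n}(b+o(1)),\qquad y\in\D_r.
\end{equation}

\begin{lemme}\label{homoclinic}
A real analytic function on $\D_{r'}$ which vanishes on $B$ is zero. Moreover $y_b\neq0$ for some $b\in B$.
\end{lemme}

\begin{proof}
The local stable manifolds of $\Delta$ cut some unstable disc along a set of positive area. They form a holomorphic motion, so their holonomy is quasiconformal and they also cut $W^u_{loc}(p)$ along a set of positive area. By Item 3 of Theorem \ref{katok} and the invariance of $B$ under $b\mapsto b/\alpha$, the closure of $B$ has positive area. This proves the first assertion.

Suppose that for each $b$ the germ of the axis at $(b,0)$ is sent by $f^m$ into the axis. Two flat parametrizations of a germ differ by an isometry. So the curve $\phi:\C\to\PP^2$ is invariant under a discrete group of isometries, and the orbit of $0$ contains $\alpha^nb$ for all $b\in B$ and $n$ large. As $B$ is not contained in a real line, this group is cocompact. Then $\phi(\C)$ is algebraic, which is excluded.

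Hence one of these germs has an image different from the axis. Fix $c\in B\setminus\{0\}$. For large $n$, this image meets $\Sigma_{c,n}$ outside the axis. We obtain $b'\in B$ whose orbit visits $\Sigma_c\setminus\{(c,0)\}$. The points $b'$ and $c$ cannot both land on $p$, because $\Sigma_c$ is sent injectively into $\{x=0\}$.
\end{proof}

The Smale--Birkhoff construction, applied to a point with $y_b\neq0$, gives a horseshoe $H$ for an iterate $f^q$. It has two vertical strips contained in $\{|x|<r'\}$, on which $f^q$ is injective and whose images are disjoint. Its local unstable manifolds are disjoint graphs $\gamma_w$ over $\D_r$, indexed by $w\in\{0,1\}^{\mathbb N}$. We have $\gamma_{iw}\subset f^q(\gamma_w)$, and $\gamma_{00\cdots}$ is the axis. We say that $w$ is \emph{finite} if it ends with zeros; then $\gamma_w$ is a piece of $W^u(p)$. By compactness, every $\gamma_w$ is a piece of a curve $\chi_w\in\mathcal C$, which depends continuously on $w$.

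There is $c>0$ such that
\begin{equation}\label{sep}
\operatorname{dist}(\gamma_w,\gamma_{w'})\geq c^{\,j}\quad\text{if $w$ and $w'$ differ among their first $j$ letters.}
\end{equation}
Hence the Bernoulli measure induces a measure of finite logarithmic energy on each transversal. In particular $Y$ contains a compact non-polar set. The vertical graphs of $H$ satisfy the same estimate, so the sets $H\cap\gamma_w$ have capacity bounded below.

\section{The transverse set is not real}\label{sec:real}

\begin{prop}\label{conic}
No non-zero real polynomial of degree at most $2$ on $\C=\R^2$ vanishes on $Y$.
\end{prop}

We assume that such a polynomial exists, and derive a contradiction.

\medskip\noindent\textbf{1) Reduction to $Y\subset\R$.}
We have $\beta Y\subset Y$. Letting $n\to\infty$ with $\beta^n/|\beta|^n\to1$, we see that the homogeneous part of lowest degree of the polynomial vanishes on $Y$. So $Y$ lies in at most two real lines through $0$. As $Y\neq\{0\}$, we may pass to an iterate and assume $\beta>0$.

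Let $b\in B$. A curve $\chi$ close to $\phi$ meets $\Sigma_b$ at one parameter $t_b(\chi)$ close to $b$. Let $\Xi_b(\chi)$ be the $y$-coordinate of the image of this point by $f^m$. The function $\Xi_b$ is holomorphic, and its differential at $\phi$ is $(\delta x,\delta y,\delta u)\mapsto c_b\,\delta y(b)$ with $c_b\neq0$. If $\chi$ is flat then $\Xi_b(\chi)\in Y$. By \eqref{graph},
$$\Xi_b(\cR^n\chi)=y_b+c_b\beta^n(y(\chi)+o(1))\qquad(\chi\in\mathcal C).$$
Choosing $b$ with $y_b\neq0$ shows that $Y$ lies in a single line, which we take to be $\R$. The formula then shows that every $c_b$ is real.

\medskip\noindent\textbf{2) A formal family of curves.}
Let $\mathcal E$ be the affine space of bounded holomorphic maps $(x,y,u)$ on $\D_r$ satisfying \eqref{norm}. Let $\mathcal E^0$ be the space of differences of two elements with the same $y(0)$. For $b\in B$ consider
$$\Theta_b(\chi)=\im\Xi_b(\chi),\qquad\Theta_b'(\chi)=G\big(\chi(t_b(\chi))\big)-|t_b(\chi)|^2 .$$
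These functions are real analytic near $\phi$, since $g$ is harmonic on $\Sigma_b$, and they vanish on flat curves.

Their differentials at $\phi$ have no common kernel in $\mathcal E^0$. Indeed, the $d\Theta_b$ give $\im\delta y=0$ on $B$, hence $\delta y=0$. The $d\Theta'_b$ then give $\re(\delta u(t)+2\bar t\,\delta x(t))=0$ on $B$, hence everywhere. As $\delta x=O(t^2)$ and $\delta u(0)=0$, this forces $\delta x=\delta u=0$.

We construct by induction polynomial maps $\Gamma_N:\C\to\mathcal E$, with $\Gamma_N(0)=\phi$ and $y(\Gamma_N(\eta))=\eta$, such that
\begin{equation}\label{HN}
\cR\Gamma_N(\eta)-\Gamma_N(\beta\eta)=O(\eta^N),\qquad\Theta(\Gamma_N(\eta))=O(\eta^N)
\end{equation}
for real $\eta$ and each $\Theta$ among the $\Theta_b,\Theta'_b$. We start with $\Gamma_1(\eta)=(t,\eta,0)$.

Given $\Gamma_N$ and $\chi\in\mathcal C$, put $\eta_n=\beta^ny(\chi)$ and $\delta_n=\cR^n\chi-\Gamma_N(\eta_n)\in\mathcal E^0$. Then $\delta_n\to0$ and
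$$\|\delta_{n+1}\|_r\leq C\|\delta_n\|_{r'}+O(\beta^{nN}),\qquad d\Theta(\delta_n)=-\Theta(\Gamma_N(\eta_n))+o(\|\delta_n\|_r).$$
Lemma \ref{sampling}, with $C\varepsilon<\beta^N/2$, yields
\begin{equation}\label{asym}
\cR^n\chi-\Gamma_N(\eta_n)=O(\beta^{nN}).
\end{equation}
Now fix $\chi$ with $y(\chi)\neq0$. The sequence $\delta_n/\eta_n^N$ is bounded, and its image by each $d\Theta$ converges. So it converges locally uniformly to some $P\in\mathcal E^0$. Put $\Gamma_{N+1}=\Gamma_N+\eta^NP$. The corresponding expressions in \eqref{HN} are analytic in $\eta$ and are $o(\eta_n^N)$ along $\eta_n$. They are therefore $O(\eta^{N+1})$, which completes the induction.

\medskip\noindent\textbf{3) Convergence.}
In the linear coordinates of $\C^3$, the $\Gamma_N$ define a formal series $\Psi(t,\eta)=\sum_ja_j(\eta)t^j$ with
$$F\circ\Psi(t,\eta)=\Psi(\alpha t,\beta\eta),\qquad a_0(\eta)=s(0,\eta).$$
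For $j\geq1$ this reads $\alpha^ja_j(\beta\eta)=DF(a_0(\eta))\,a_j(\eta)+P_j(a_0,\dots,a_{j-1})$, where $P_j$ is a polynomial. The matrix $DF(a_0)$ is invertible on a disc $\overline\D_\rho$. Subtracting a Taylor polynomial of high degree from $a_j$ turns the equation into a contraction. By induction, each $a_j$ is holomorphic on $\overline\D_\rho$.

Let $\chi\in\mathcal C$ with $|y(\chi)|\leq\rho$. Suppose that its Taylor coefficients of order less than $j$ are the $a_i(y(\chi))$. The difference between the $j$-th coefficient of $\cR^n\chi$ and $a_j(\eta_n)$ then evolves by uniformly invertible matrices. It decays faster than any exponential by \eqref{asym}, so it is zero. Thus $\chi=\Psi(\cdot,y(\chi))$, and Cauchy's estimates give
\begin{equation}\label{fock}
\|a_j(\eta)\|^{1/j}\leq Cj^{-1/2}\qquad(\eta\in Y\cap\overline\D_\rho,\ j\geq1).
\end{equation}

Let $M_k(\rho)$ be the maximum of $1$ and of the $\|a_j\|_\rho^{1/j}$ for $1\leq j\leq k$. Write $\Psi(t,\eta)=F^{-1}\circ\Psi(\alpha t,\beta\eta)$ with a local inverse of $F$, and apply Cauchy's estimates to the truncated series. We get $M_k(\rho)\leq CM_k(\beta\rho)$, with $C$ independent of $k$. Fix a compact non-polar set $Y_0\subset Y\cap\overline\D_{\beta\rho}$. By \eqref{two} and \eqref{fock}, $M_k(\beta\rho)\leq CM_k(\rho)^{1-\theta}$. Hence $M_k(\rho)$ is bounded.

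Inequality \eqref{two} holds with the same $\theta$ for the sets $\beta^iY_0$ in the discs $\D_{\beta^i\rho}$. Applying it $i$ times to $\frac1j\log\|a_j\|+\frac12\log j-C$, we obtain
$$\|a_j(\eta)\|^{1/j}\leq Cj^{-(1-(1-\theta)^i)/2}\qquad(|\eta|\leq\beta^i\rho).$$
So for each $\varepsilon>0$ there is $\rho_\varepsilon>0$ such that $\Psi$ is holomorphic on $\C\times\D_{\rho_\varepsilon}$, and $\log\|\Psi\|\leq C_\varepsilon(1+|t|)^{2+\varepsilon}$ there.

\medskip\noindent\textbf{4) Conclusion.}
The function $V=G\circ\Psi$ satisfies $V(t,\eta)=d^{-n}V(\alpha^nt,\beta^n\eta)$. This formula extends it to a plurisubharmonic function on $\C^2$. Fix $t$ and put $v=V(t,\cdot)-|t|^2$. This function vanishes on $\beta^{-n}Y_0$ for all $n$. Let $S_n$ be the supremum of $v^+$ on $\D_{\beta^{-n}\rho}$. Step 3 gives $S_n=O(d^{n\varepsilon/2})$ for every $\varepsilon$, while \eqref{two} gives $S_n\leq(1-\theta)S_{n+1}$. So $S_n=0$ for all $n$, and $v\equiv0$ by Liouville's theorem.

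Hence $\Psi(\cdot,\eta)$ is flat for every small complex $\eta$. This contradicts $Y\subset\R$ and proves Proposition \ref{conic}.\qed

\section{The stable direction is holomorphic}\label{sec:jet}

\begin{prop}\label{field}
There is a holomorphic vector field $J=\partial_y+k(x)\partial_x$ along the axis with the following properties.
\begin{enumerate}
\item For every $b\in B$, the vector $J(b)$ is tangent to $\Sigma_b$.
\item Assume that two iterates of $f$ are locally invertible at $(x_1,0)$ and $(x_2,0)$ respectively, send these points to the same point, and send the axis to two transverse germs. Then the images of $J(x_1)$ and $J(x_2)$ are collinear.
\end{enumerate}
\end{prop}

\noindent\textbf{1) Interpolation of the potential.}
By Proposition \ref{conic} there are $\chi^0=\phi,\chi^1,\dots,\chi^5\in\mathcal C$ such that no real conic contains the six points $y^i=y(\chi^i)$. We use the following consequence of Taylor's formula.
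\begin{quote}
$(*)$ If a $C^3$ function vanishes at six points $\beta^n(y^i+o(1))$, then its $2$-jet at $0$ is $O(|\beta|^n)$ times its $C^3$ norm.
\end{quote}
Let $\mathcal A$ be the space of functions $Q=\sum_{i+j\leq2}Q_{ij}(x,\bar x)y^i\bar y^j$, with $Q_{ij}$ bounded and holomorphic on $\D_r^2$. On the graph \eqref{graph} of $\cR^n\chi^i$ we have $g=|t|^2-\re u(t)$, which is holomorphic in $(x,\bar x)\in\D_r^2$. So for large $n$ there is a unique $Q_n\in\mathcal A$ equal to $g$ on these six graphs.

We claim that $\|Q_n\|_r$ is bounded. The function $(dQ_n-\re h)\circ f^{-1}$ equals $g$ on the six graphs of index $n+1$. So $Q_{n+1}$ is its interpolation polynomial, and $(*)$, applied in the complexified variables, gives
$$\|Q_{n+1}\|_r\leq C(1+\|Q_n\|_{r'}).$$
For $b\in B$, let $j_b(Q)$ be the $2$-jet of $Q|_{\Sigma_b}$ at $(b,0)$. These linear maps have no common kernel in $\mathcal A$: by Lemma \ref{homoclinic}, their vanishing kills $Q_{00}$, then the terms of degree $1$, then those of degree $2$. Since $g$ is harmonic on $\Sigma_b$ and equals $Q_n$ at six points of this disc, $(*)$ gives
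$$|j_b(Q_n)-j_b(g)|\leq C_b|\beta|^n(1+\|Q_n\|_r).$$
By Lemma \ref{sampling}, $\|Q_{n+1}\|_r\leq\frac12\|Q_n\|_r+C$ for large $n$, which proves the claim.

Let $Q$ be a cluster value of $(Q_n)$. It satisfies $Q(x,0)=|x|^2$ and $j_b(Q)=j_b(g)$ for all $b\in B$.

\medskip\noindent\textbf{2) The Levi form of $Q$.}
Along the axis, consider the real analytic $(1,0)$-form
$$\omega=\partial_{\bar x}(\partial Q)=dx-k(x)\,dy,\qquad k=-\partial_{\bar x}\partial_yQ .$$
Fix $b\in B$. Near $z=f^m(b,0)=(0,y_b)$, define $Q'$ by $Q'\circ f^m-d^mQ=g\circ f^m-d^mg$; the right hand side is pluriharmonic. Let $\chi$ be the image of the axis near $z$, with its flat parameter $t$. We have $Q'=g$ on $\chi$, so the derivative of $Q'$ along $\chi$ is $O(|x|)$.

Let $c\in B$. The graph $\Sigma_{c,n}$ meets $\chi$ at a point $z_n$, which is the image of a point of $B$. So $Q'$ and $g$ have the same derivative along $\Sigma_{c,n}$ at $z_n$. By \eqref{vert} and Lemma \ref{expansion}, the harmonic function $g|_{\Sigma_{c,n}}$ equals $d^{-n}(|c|^2+o(1))$, so this derivative is $o(d^{-n})$. The slope of $\Sigma_{c,n}$ is $o(d^{-n/2})$. Together these facts give
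$$\partial_yQ'(z_n)=o(d^{-n}),\qquad x(z_n)=\alpha^{-n}(c+o(1)).$$
Let $n\to\infty$ with $\alpha^n/|\alpha|^n\to1$. Since no real conic contains $B$, the $2$-jet at $z$ of the real analytic function $\partial_yQ'|_\chi$ vanishes.

Consequently $\omega'=\partial_{\bar t}(\partial Q'|_\chi)$ and $\partial_{\bar t}\omega'$ both vanish on $\partial_y$ at $z$. Since $\omega'(\chi')\equiv1$, the form $\partial_{\bar t}\omega'$ also vanishes on $\chi'$, so it is zero at $z$. Now $(f^m)^*\omega'$ is a constant multiple of $\omega$. Hence $\omega$ vanishes on the tangent line of $\Sigma_b$, and $\partial_{\bar x}k(b)=0$. By Lemma \ref{homoclinic}, $k$ is holomorphic, and Item 1 is proved.

Along the axis we have
$$\partial\bar\partial Q=\omega\wedge\bar\omega+(\partial_y\partial_{\bar y}Q-|k|^2)\,dy\wedge d\bar y .$$
This form vanishes on the tangent line of $\Sigma_b$, because $g$ is harmonic there. So the last coefficient vanishes on $B$, hence everywhere. The kernel of the Levi form of $Q$ is thus spanned by $J$.

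\medskip\noindent\textbf{3) Crossings.}
In the situation of Item 2, transport $Q_n$ by the two iterates as in Step 2, using one local potential of $T$ at the crossing point. We obtain two functions $Q_n',Q_n''$, bounded in $C^3$, each equal to this potential on six curves. By transversality, the two images of the function $y$ form a coordinate system. In it, $Q_n'-Q_n''$ vanishes at $36$ points of the form $\beta^n(y^i+o(1),y^j+o(1))$. A real polynomial of degree $2$ on $\C^2$ vanishing at all $(y^i,y^j)$ is zero. So, as in $(*)$, the $2$-jet of $Q_n'-Q_n''$ tends to $0$. The two limits have the same Levi form, hence the same kernel.\qed

\section{Crossings of unstable manifolds}\label{sec:cross}

\subsection{The field $J$ along the horseshoe}

The relation $Df\cdot J(t)=\beta J(\alpha t)$ holds on $B/\alpha$, hence near $0$. It extends $J$ to a holomorphic section of $\phi^*T\PP^2$ over $\C$. When $w$ is finite, $\chi_w$ is a reparametrization of $\phi$. We let $J_w$ be the corresponding reparametrization of $J$, normalized by a constant as in the next proof.

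\begin{lemme}\label{growth}
The map $w\mapsto J_w$ extends continuously to all words. There are constants $C,K$ such that $\|J_w(0)\|\geq1/C$ and $\|J_w(t)\|\leq C(1+|t|)^K$ for all $w$ and $t$.
\end{lemme}

\begin{proof}
For finite $w$, write on $\gamma_w$
$$J_w=e_w(x)\big(\partial_y+k_w(x)(\partial_x+\gamma_w'(x)\partial_y)\big),\qquad e_w(0)=1 .$$
As $f^q$ is locally invertible on the strips, $e_w$ has no zero and $k_w$ is holomorphic on $\D_r$. The function $e_w$ is the normalized product of the normal derivatives of $f^q$ along the backward orbit. Backward images of $\gamma_w$ shrink exponentially, so this product is bounded above and below, and is continuous in $w$.

The invariance of $J$ gives $\|k_{iw}\|_r\leq C(1+\|k_w\|_{r'})$. By Proposition \ref{field} and continuity, $J_w$ is tangent to the vertical graphs of $H$ at the points of $H\cap\gamma_w$. So $k_w$ is uniformly bounded there, and \eqref{two} gives $\|k_w\|_{r'}\leq C(1+\|k_w\|_r)^{1-\theta}$. It follows that the $k_w$ are uniformly bounded. Their limits are determined by their values on $H$, which proves continuity on the graphs.

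Finally, $\chi_w(\D_R)$ is the image of a piece of a graph by $f^{qj}$, with $j=O(\log R)$. The derivative of $f$ is bounded, and the normal derivative of $f^q$ is bounded below on the strips. This gives continuity on $\C$ and the growth estimate.
\end{proof}

We say that a crossing $\chi_w(t)=\chi_{w'}(t')$ in $\PP^2$ is \emph{regular} if it is transverse and does not lie on the postcritical set $\bigcup_{n\geq1}f^n(\mathrm{Crit}\,f)$.

\begin{lemme}\label{regular}
At a regular crossing, $J_w(t)$ and $J_{w'}(t')$ are non-zero, collinear, and transverse to both curves. For all but countably many $w$, every crossing of $\chi_w$ with $\phi$ is regular.
\end{lemme}

\begin{proof}
For finite words the first assertion is Proposition \ref{field}, which only requires the local invertibility of the iterates involved. This condition and transversality are open, so the general case follows by approximation.

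Each $\chi_w(\C)$ is an increasing union of images of graphs by the maps $f^{qj}$. These maps are finite and the graphs are disjoint. So a point of $\PP^2$ lies on at most countably many $\chi_w$. Since $\phi$ is not algebraic, it meets the postcritical set at countably many points. Lastly, the preimages of $\phi(\C)$ are covered by countably many discs. Each of them is contained in one graph, or is tangent to at most countably many graphs \cite[Section 6]{BLS}.
\end{proof}

\subsection{Existence of crossings}

\begin{prop}\label{meet}
Every flat curve $\psi$ has an isolated intersection with $\phi$ in $\PP^2$.
\end{prop}

\begin{proof}
Suppose not. Let $\mathcal O$ and $\mathcal O'$ be the closures of the orbits of $\phi$ and $\psi$ under translations, rotations and scalars. Isolated intersections persist under perturbation, so there is none between a curve of $\mathcal O$ and a curve of $\mathcal O'$. The set $\mathcal O$ contains the $\chi_w$ and is invariant under $\cR$.

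Choose a translation invariant probability measure on $\mathcal O'$ modulo scalars, and let $S$ be the average of the currents $\psi'_*[\D]$. By compactness, if $\mathbf B\subset\PP^2$ is a small ball, the components of $\psi'^{-1}(\mathbf B)$ have diameter at most $1$. By translation invariance, $S|_{\mathbf B}$ is an integral of currents of integration on their images, which are closed curves in $\mathbf B$. So $S$ is closed. We normalize its mass to $1$, and let $U\leq G$ be a logarithmically homogeneous potential of $S$ on $\C^3$.

Up to a pluriharmonic function, $U$ is locally an integral of negative potentials of these curves. Along $\chi\in\mathcal O$, each of these potentials is harmonic or identically $-\infty$. By Harnack's principle, the same holds for $U\circ\chi$. A harmonic function bounded above by $|t|^2$ is a polynomial of degree at most $2$. Hence, for every $w$,
$$v_n(t)=d^{-n}(G-U)\big(F^n\circ\chi_w(t)\big)$$
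is either identically $+\infty$ or a non-negative quadratic polynomial with Laplacian $4$.

By \eqref{sep}, the union of the graphs $\gamma_w$ is not pluripolar. So $U$ is finite on one of them, and therefore at one point of $\{x=0\}$. Thus $\varphi(y)=(G-U)(s(0,y))$ is a non-negative superharmonic function, not identically $+\infty$. Its mean on the circle of radius $|\beta|^n$ is $O(n)$. So $\sum d^{-n}\varphi(\beta^ny)$ is finite outside a polar set.

Take three points $b_1,b_2,b_3\in B$ which are not on a real line. If $w$ begins with many zeros, $\chi_w$ meets the $\Sigma_{b_i}$ at three non-aligned parameters $t_i$. By \eqref{sep}, for almost every such $w$ these three points land on $\{x=0\}$ outside the polar set. Then $v_n(t_i)\to0$ for $i=1,2,3$. Since $\sqrt{v_n}$ is convex, $v_n$ tends to $0$ on a triangle. This contradicts $\Delta v_n=4$.
\end{proof}

\section{The stable direction is algebraic}\label{sec:alg}

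Let $\mathbb F=\PP(T\PP^2)$ be the threefold of pairs formed by a point and a line through it. The line tangent to $J_w(t)$ is represented by $\ell_w(t)=\chi_w(t)\wedge J_w(t)\in\Lambda^2\C^3$. By Lemma \ref{growth}, $\ell_w$ is entire and
$$\|\ell_w(0)\|\geq1/C,\qquad\|\ell_w(t)\|\leq C(1+|t|)^Ke^{2|t|^2}.$$

\begin{prop}\label{algebraic}
The curve $(\phi,[J])$ is not Zariski dense in $\mathbb F$.
\end{prop}

\begin{proof}
Suppose that it is. Let $V_n$ be the space of polynomials of bidegree $(n,n)$ on $\mathbb F$, which has dimension $(n+1)^3$. Then
$$\|P\|=\sup_{w,\,t}\ |P(\chi_w(t),\ell_w(t))|\,e^{-3n|t|^2}(1+|t|)^{-Kn}$$
is a norm on $V_n$. The constants below do not depend on $n$.

\medskip\noindent\textbf{1) Separated crossings.}
By Proposition \ref{meet} and the compactness of flat curves, there are $R\geq1$ and $j_0$ with the following property. For every flat curve $\psi$ and every word $w=0^{j_0}w'$, the discs $\psi(\D_R)$ and $\chi_w(\D_R)$ meet. Increasing $j_0$, we also have $\chi_w(\D_R)\subset f^{qj_0}(\gamma_{w'})$.

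Choose $N=2^j$ between $n^{5/4}$ and $2n^{5/4}$. Let $\mathcal W$ be the set of the $N$ finite words $0^{j_0}w'$ where $w'$ has only zeros after its $j$-th letter. By \eqref{sep}, the graphs $\gamma_{w'}$ are $N^{-C}$-separated. By \L ojasiewicz's inequality, the preimage by $f^{qj_0}$ of a ball of radius $\delta$ is covered by a bounded number of balls of radius $C\delta^{1/C}$. So a ball of radius $N^{-C'}$ meets a bounded number of the discs $\chi_w(\D_R)$, $w\in\mathcal W$.

It follows that every flat curve $\psi$ meets these discs at parameters $s_1,\dots,s_{N'}\in\D_R$ such that
$$N/C\leq N'\leq N,\qquad|s_i-s_l|\geq N^{-C}\quad(i\neq l).$$

\noindent\textbf{2) The auxiliary polynomial.}
For $w\in\mathcal W$, choose a coordinate of $\ell_w$ of maximal modulus at $0$. Let $\Pi_w$ be the monic polynomial of its zeros in $\D_{4R}$. By Jensen's formula and Harnack's inequality, $\Pi_w$ has bounded degree and $|\Pi_w|\leq C\|\ell_w\|$ on $\D_R$.

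Let $M=\lceil n^{3/2}\rceil$. We ask that $P(\chi_w,\ell_w)$ be divisible by $t^M\Pi_w^n$ for every $w\in\mathcal W$. This imposes at most $N(M+Cn)=O(n^{11/4})$ linear conditions. For large $n$ there is a solution with $\|P\|=1$. The maximum principle on $\D_{8R}$ gives
\begin{equation}\label{small}
|P(\chi_w(t),\ell_w(t))|\leq e^{Cn}\,2^{-M}\,\|\ell_w(t)\|^n\qquad(w\in\mathcal W,\ t\in\D_R).
\end{equation}

\noindent\textbf{3) Conclusion.}
Choose $(w^*,t^*)$ at which the expression defining $\|P\|$ exceeds $1/2$. By continuity, we may take $w^*$ outside the countable set of Lemma \ref{regular}. Put
$$\psi=\tau_{t^*}\chi_{w^*},\qquad\ell(s)=e^{-4\overline{t^*}s-2|t^*|^2}(1+|t^*|)^{-K}\ell_{w^*}(t^*+s),\qquad p=P(\psi,\ell).$$
Then $|p(0)|>1/2$, while $\|\ell\|\leq C$ and $|p|\leq e^{Cn}$ on $\D_{10R}$.

At each parameter $s_i$ of Step 1, the crossing with the corresponding $\chi_w$ is regular. By Lemma \ref{regular}, $\psi(s_i)$ and $\ell(s_i)$ are bounded multiples of $\chi_w(t)$ and $\ell_w(t)/\|\ell_w(t)\|$, for some $t\in\D_R$. So \eqref{small} gives $|p(s_i)|\leq e^{Cn}2^{-M}$. Hermite's interpolation formula at the points $s_i$ now yields
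$$\tfrac12<|p(0)|\leq e^{Cn}\,2^{-N/C}+N^{CN}\,e^{Cn}\,2^{-M}.$$
Since $n\ll N$ and $N\log N\ll M$, the right hand side tends to $0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

The first three items are equivalent by Section \ref{sec:unst}.

\subsection{A minimal exponent implies Item 4}

Assume first that $\nu$ is carried by an algebraic curve. It is then carried by a cycle of irreducible curves. The return map, of some order $m$, has degree $d^m$ on the normalization, which therefore has genus $0$ or $1$. The measure $\nu$ induces its measure of maximal entropy and is absolutely continuous. In genus $0$, the return map is a Latt\`es map by \cite{Z}.

Assume now that $\nu$ is not carried by a curve. By Proposition \ref{algebraic}, the Zariski closure of $(\phi,[J])$ is an irreducible invariant surface $Z\subset\mathbb F$. It has some degree $e\geq1$ over $\PP^2$, and it contains the curves $(\chi_w,[J_w])$. In particular it contains the stable direction at each point of $H$.

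\medskip\noindent\textbf{1) We have $e=1$.}
Every non-empty open subset of $H$ is Zariski dense. So the periodic points of $H$ above which $Z$ has exactly $e$ points are dense in $H$. At such a point these $e$ directions are permuted by the differential of the return map, so they are eigendirections. Hence $e\leq2$.

If $e=2$, then $Z$ contains the unstable direction at every point of $H$, and so it contains the tangent directions of every $\chi_w$. By Proposition \ref{meet} and Lemma \ref{regular}, the curves $\chi_w$ cross $\phi$ regularly at infinitely many points of $\PP^2$. Above each of them, $Z$ contains three directions: the two tangents and $J$. It then contains infinitely many fibers of $\mathbb F\to\PP^2$, which is impossible for an irreducible surface dominating $\PP^2$.

\medskip\noindent\textbf{2) The foliation is a pencil of lines.}
So $Z$ defines an invariant foliation $\mathcal F$ of $\PP^2$. We argue as in Favre--Pereira \cite{FP}. If $\delta$ is the degree of $\mathcal F$, its tangent bundle is $\mathcal O(1-\delta)$. The differential of $f$ gives a non-zero morphism $\mathcal O(1-\delta)\to\mathcal O(d(1-\delta))$, so $\delta\leq1$.If $\delta=1$, then $\mathcal F$ is generated by a global vector field $X$ with $Df\cdot X=c\,X\circ f$ for a constant $c$. At a periodic point $z\in H$ where $X\neq0$, this field spans the stable direction, so $|c|<1$. From $f^n(\exp(tX)z)=\exp(c^ntX)f^n(z)$ we see that $T$ vanishes on the non-constant entire curve $t\mapsto\exp(tX)z$. This is impossible. Hence $\delta=0$, and $\mathcal F$ is a pencil of lines $\pi:\PP^2\dashrightarrow\PP^1$. We have $\pi\circ f=\vartheta\circ\pi$, with $\vartheta$ of degree $d$.

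\medskip\noindent\textbf{3) The factor is a Latt\`es map.}
The disc $W^s_{loc}(p)$ is tangent to $\mathcal F$ at infinitely many points of $H$, so it lies in a line of the pencil. By Theorem \ref{katok}, so do the local stable manifolds of $\Delta$, and the local unstable manifolds are transverse to the pencil. Take an ergodic component of $\nu$, for our iterate of $f$, which charges $\Delta$. Its image by $\pi$ is absolutely continuous and has exponent $\frac12\log d$. By Ledrappier's formula \cite{L} its entropy is $\log d$. So $\vartheta$ is a Latt\`es map by \cite{Z}.

\subsection{Item 4 implies a minimal exponent}

If $\nu$ is carried by a cycle of Latt\`es curves, it induces their measure of maximal entropy. Its exponent along the curves is $\frac12\log d$, and this must be $\lambda_1$.

Suppose that $\pi\circ f=\vartheta\circ\pi$ with $\vartheta$ a Latt\`es map, after passing to an iterate and to an ergodic component. The center of the pencil is superattracting, so it lies outside the support of $\nu$. The exponent of $\pi_*\nu$ is thus an exponent of $\nu$. It is positive, and equals $\frac12\log d$ unless $\pi_*\nu$ is carried by a postcritical cycle. In that last case $\nu$ lives on finitely many lines. Having positive entropy, it would have a second positive exponent along them, which is excluded.\qed

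\section{Examples}\label{sec:ex}

Let $\vartheta=[P:Q]$ be a Latt\`es map of degree $d$, where $P,Q$ are polynomials in $(z_0,z_1)$, and let $\varepsilon\neq0$ be small.

For arbitrary forms $A_0,A_1$ and $A_2\neq0$ of degree $d-1$ in $(z_0,z_1)$, the map
$$[P+z_2A_0:Q+z_2A_1:z_2(\varepsilon A_2+z_2^{d-1})]$$
induces $\vartheta$ on the line $\{z_2=0\}$. The transverse exponent of the Latt\`es measure is $\log|\varepsilon|+O(1)$. We get the first alternative of Item 4, with no condition on $A_0$ and $A_1$. Examples carried by smooth cubics are studied in \cite{BDM}.

For a non-zero form $A$ of degree $d$ in $(z_0,z_1)$, the map
$$[P:Q:z_2^d+\varepsilon A]$$
preserves a pencil of lines and contracts these lines near $\{z_2=0\}$. The natural extension of the Latt\`es measure gives an invariant measure of entropy $\log d$ on the attracting set, with $\lambda_1=\frac12\log d$. On this set, $z_2$ is $\varepsilon A+O(\varepsilon^d)$ evaluated at the previous point. So $\log|z_2|$ has bounded integrals on unstable discs, and $\lambda_2$ is finite. The non-algebraic attractor of Jonsson--Weickert \cite{JW} is of this form.

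\begin{thebibliography}{99}\small
\bibitem{At} G. Atkinson, Recurrence of co-cycles and random walks, \emph{J. London Math. Soc.} 13 (1976).
\bibitem{BLS} E. Bedford, M. Lyubich, J. Smillie, Polynomial diffeomorphisms of $\C^2$, IV, \emph{Invent. Math.} 112 (1993).
\bibitem{BD} F. Berteloot, C. Dupont, Une caract\'erisation des endomorphismes de Latt\`es par leur mesure de Green, \emph{Comment. Math. Helv.} 80 (2005).
\bibitem{BL} F. Berteloot, J.-J. Loeb, Une caract\'erisation g\'eom\'etrique des exemples de Latt\`es de $\PP^k$, \emph{Bull. Soc. Math. France} 129 (2001).
\bibitem{BDM} A. Bonifant, M. Dabija, J. Milnor, Elliptic curves as attractors in $\PP^2$, \emph{Experiment. Math.} 16 (2007).
\bibitem{BrD} J.-Y. Briend, J. Duval, Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\C\PP^k$, \emph{Acta Math.} 182 (1999).
\bibitem{CD} S. Cantat, C. Dupont, Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy, \emph{J. Eur. Math. Soc.} 22 (2020).
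\bibitem{Da} S. Daurat, Hyperbolic saddle measures and laminarity for holomorphic endomorphisms of $\PP^2\C$, arXiv:1603.08036.
\bibitem{dT1} H. De Th\'elin, Sur la construction de mesures selles, \emph{Ann. Inst. Fourier} 56 (2006).
\bibitem{dT2} H. De Th\'elin, Sur les exposants de Lyapounov des applications m\'eromorphes, \emph{Invent. Math.} 172 (2008).
\bibitem{dTN} H. De Th\'elin, F. Nguyen Van Sang, \'Etude des mesures hyperboliques pour les applications m\'eromorphes, arXiv preprint (2015).
\bibitem{DDG} J. Diller, R. Dujardin, V. Guedj, Dynamics of meromorphic maps with small topological degree III, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).
\bibitem{Di} T.-C. Dinh, Attracting current and equilibrium measure for attractors on $\PP^k$, \emph{J. Geom. Anal.} 17 (2007).
\bibitem{Duj} R. Dujardin, Fatou directions along the Julia set for endomorphisms of $\C\PP^k$, \emph{J. Math. Pures Appl.} 98 (2012).
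\bibitem{DT} C. Dupont, V. Tapiero, On slice measures of Green currents on $\C\PP^2$, arXiv:2310.16425.
\bibitem{Fa} N. Fakhruddin, The algebraic dynamics of generic endomorphisms of $\PP^n$, \emph{Algebra Number Theory} 8 (2014).
\bibitem{FP} C. Favre, J. V. Pereira, Foliations invariant by rational maps, \emph{Math. Z.} 268 (2011).
\bibitem{GK} L. Guth, N. H. Katz, Algebraic methods in discrete analogs of the Kakeya problem, \emph{Adv. Math.} 225 (2010).
\bibitem{JW} M. Jonsson, B. Weickert, A nonalgebraic attractor in $\PP^2$, \emph{Proc. Amer. Math. Soc.} 128 (2000).
\bibitem{Jo} J.-L. Journ\'e, A regularity lemma for functions of several variables, \emph{Rev. Mat. Iberoam.} 4 (1988).
\bibitem{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).
\bibitem{L} F. Ledrappier, Quelques propri\'et\'es ergodiques des applications rationnelles, \emph{C. R. Acad. Sci. Paris} 299 (1984).
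\bibitem{QZ} M. Qian, S. Zhu, SRB measures and Pesin's entropy formula for endomorphisms, \emph{Trans. Amer. Math. Soc.} 354 (2002).
\bibitem{Ta} V. Tapiero, Invariant foliations for endomorphisms of $\PP^2$ with a pluripotentialist product structure, arXiv:2403.17023.
\bibitem{Z} A. Zdunik, Parabolic orbifolds and the dimension of the maximal measure for rational maps, \emph{Invent. Math.} 99 (1990).
\end{thebibliography}

\end{document}
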